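# When does the winner take it all? Sharp criteria for explosion and for competing first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two infections compete on a configuration model. We give a necessary and sufficient condition for the loser to capture only a bounded number of vertices. It applies to degree sequences with minimum degree at least two and a finite-mean limit, and to all continuous passage-time laws. Deijfen and van der Hofstad conjectured that the condition is explosion of the approximating branching process. For i.i.d. degrees we prove this when the degrees have a finite moment of some order greater than one, and we show that no moment assumption of order $1+o(1)$ suffices. The main tool is a series test that decides explosion for every Bellman–Harris process with positive lifetimes.

## 1. Introduction and results

### 1.1 The model

Let $G_n$ be the configuration model with degrees $d_1,\dots,d_n\ge2$, which may depend on $n$, and even total degree $\ell_n$. Let $D_n$ be the degree of a uniform vertex. We assume
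$$D_n\xrightarrow{d}D,\qquad \mathbb ED_n\to\mathbb ED<\infty,\qquad \mathbb P(D=2)<1. \tag{A}$$
Here $n$ may run through any infinite set of integers. Define $B$ by $\mathbb P(B=k)=(k+1)\mathbb P(D=k+1)/\mathbb ED$, and define $B_n$ from $D_n$ in the same way. Then $B_n,B\ge1$, and $B_n\to B$ in total variation.

The edges carry i.i.d. pairs of weights $(X_1(e),X_2(e))$. Each coordinate has an atomless law on $(0,\infty)$, and the two coordinates may be dependent. At time $0$, two distinct uniform vertices $o_1,o_2$ are infected with types 1 and 2. A vertex infected with type $i$ at time $s$ infects the other end of an incident edge $e$ at time $s+X_i(e)$, unless that vertex is already infected. Competing infection paths are edge-disjoint, so ties between the types have probability zero.

Let $N_i(n)$ be the final number of type $i$ vertices, and put $N_{\rm los}(n)=\min(N_1(n),N_2(n))$. We write "whp" for "with probability tending to one".

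On a Galton–Watson tree with offspring law $B$ and i.i.d. edge weights distributed as $X$, let $T(x)$ be the weighted distance from the root to $x$. The *explosion time* is
$$V=\lim_{r\to\infty}\min_{|x|=r}T(x).$$
By König's lemma, $V\le t$ if and only if infinitely many vertices have $T(x)\le t$, if and only if some infinite ray from the root has weight at most $t$. We call $(B,X)$ *explosive* if $\mathbb P(V<\infty)>0$. This is the same as explosion of the Bellman–Harris process with offspring $B$ and lifetime $X$.

### 1.2 Previous results

**Competition.** Deijfen and van der Hofstad [6] considered i.i.d. power-law degrees with exponent $\tau\in(2,3)$ and exponential weights. They proved that $N_{\rm los}(n)$ converges in distribution to a finite limit, and that either type can win. They conjectured that the result "remains valid precisely when the explosion time of the corresponding continuous-time branching process is finite".

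The strongest extension I know is due to van der Hofstad [11]. It allows independent continuous weights for the two types, at least one of them explosive. It still requires i.i.d. degrees with $\mathbb P(D>x)\asymp x^{1-\tau}$ and $\tau\in(2,3)$. Finite-variance degrees with exponential weights are treated in [1], and infinite-mean degrees in [7].

**Explosion.** Put $g(u)=1-\mathbb E(1-u)^B$, and let $F$ be the distribution function of $X$. For supercritical $B$ the following criteria are known.

- For exponential $X$, explosion is equivalent to $\int_{0+}du/(g(u)-u)<\infty$ [10, Chapter V].
- Extending work of Sevast'yanov [13], Vatutin [14] showed that explosion is equivalent to $\int_{0+}F^{-1}(u/g(u))\,du/u<\infty$, under a condition that makes $F$ behave polynomially at zero.
- Amini, Devroye, Griffiths and Olver [3] characterized explosion for arbitrary $F$ when $B$ is *plump*, meaning that $\mathbb P(B\ge x^{1+\varepsilon})\ge1/x$ for some $\varepsilon>0$ and all large $x$.

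See also [8, 9] and the account in [2]. I know of no earlier explicit criterion that restricts neither law.

### 1.3 A series test for explosion

In this subsection and in Section 2, $B$ is any random variable in $\{0,1,2,\dots\}$ with $1<\mathbb EB\le\infty$, and $X$ is any random variable in $(0,\infty)$.

For $M>1$ define $\alpha(M)>0$ and $\theta(M)$ by
$$M\,\mathbb Ee^{-\alpha(M)X}=1,\qquad \theta(M)=\frac{\log M}{\alpha(M)}.$$
So $\alpha(M)$ is the Malthusian rate for mean offspring $M$, and $\theta(M)$ is the time needed to grow by a factor $M$ at that rate. The function $\theta$ is positive and continuous. By Jensen's inequality it is nonincreasing.

Fix $u_0\in(0,\frac12]$ with $g(u_0)>u_0$, and set
$$u_{k+1}=g^{-1}(u_k),\qquad M_k=\frac{u_k}{u_{k+1}},\qquad S=\sum_{k\ge0}\theta(M_k).$$

**Theorem 1.** *The pair $(B,X)$ is explosive if and only if $S<\infty$. In that case $\mathbb P(V\le\varepsilon)>0$ for every $\varepsilon>0$.*

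### 1.4 The competition theorem

Return to (A), and take $u_0=\frac12$. For large $n$, define $u_{n,k}$ and $M_{n,k}$ as above with $B_n$ in place of $B$. Put
$$S_n=\sum_{k:\ u_{n,k}\ge1/n}\theta(M_{n,k}).$$
Write $S^i$ and $S^i_n$ for the sums computed with $X=X_i$. We always have $\liminf S_n^i\ge S^i$ (Section 3).

To describe the limit, take independent trees $\mathcal T_1,\mathcal T_2$ with roots $o_1,o_2$. The roots have offspring law $D$, all other vertices have offspring law $B$, and the edges carry i.i.d. copies of $(X_1,X_2)$. Let $T_i(y)$ be the type $i$ distance from $y$ to its root. Let $V_i(y)$ be the type $i$ explosion time of the subtree rooted at $y$, and put $W_i=V_i(o_i)$. For $a>0$ define
$$\mathcal L(a)=\{x\in\mathcal T_2:\ T_2(y)<a+V_1(y)\text{ for every $y$ on the path from $o_2$ to $x$}\}.$$
If $W_1<W_2$, put $\mathcal L=\mathcal L(W_1)$. If $W_2<W_1$, define $\mathcal L$ with the types exchanged.

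**Theorem 2.** *Assume* (A).

**(a)** *Tightness of $N_{\rm los}(n)$ is decided as follows, up to exchanging the types.*

| Case | $N_{\rm los}(n)$ is tight |
|---|---|
| $S^1,S^2<\infty$ | if and only if $S_n^1\to S^1$ and $S_n^2\to S^2$ |
| $S^1<\infty=S^2$ | if and only if $\limsup S_n^1<\infty$ |
| $S^1=S^2=\infty$ | never |

**(b)** *Suppose that $\min(S^1,S^2)<\infty$ and that $S^i_n\to S^i$ in $[0,\infty]$ for $i=1,2$. Then $\mathcal L$ is almost surely finite, and*
$$\big(N_1(n)/n,\ N_{\rm los}(n)\big)\xrightarrow{d}\big(\mathbf 1_{\{W_1<W_2\}},\ |\mathcal L|\big). \tag{1}$$
*Type $i$ wins with positive limiting probability if and only if $S^i<\infty$.*

**(c)** *If $S^1_n\to\infty$ and $S_n^2\to\infty$, then $N_{\rm los}(n)\to\infty$ in probability.*

For i.i.d. degrees we add one half-edge when the total degree is odd. The next theorem settles the conjecture of [6] for finite-mean degrees.

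**Theorem 3.** *Let the degrees be i.i.d. copies of $D\ge2$, with $\mathbb P(D=2)<1$.*

**(a)** *Suppose $\mathbb ED^{1+\varepsilon}<\infty$ for some $\varepsilon>0$. If at least one type is explosive, then* (1) *holds. Otherwise $N_{\rm los}(n)\to\infty$ in probability.*

**(b)** *Let $0\le\varphi(x)\le x^{1+o(1)}$. There is a law $D$ with $\mathbb ED<\infty$ and $\mathbb E\varphi(D)<\infty$ such that, for exponential weights with any two rates, both types are explosive but $N_{\rm los}(n)\to\infty$ in probability along a subsequence.*

Compared with [6, 11], these results remove the power-law and i.i.d. assumptions on the degrees, and they give an explicit condition that is also necessary. They also cover dependent $X_1(e),X_2(e)$, as conjectured in [11]. They do not determine the order of $N_{\rm los}(n)$ when it is unbounded.

### 1.5 Examples

Put $z_k=\log(1/u_k)$. We use $g(u)/u\asymp\mathbb E\min(B,1/u)$ and $S=\sum_k(z_{k+1}-z_k)/\alpha(M_k)$. In each example the two weight laws agree up to a change of speed. In the first two the degrees are i.i.d., and $z_{k+1}/z_k\to1$.

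1. **The exponent $\tau=3$.** Let $\mathbb P(D>x)\asymp x^{-2}(\log x)^\beta$ with $\beta>-1$, and let $F(t)\asymp t^\rho$ at zero. Then $\alpha(M_k)\asymp z_k^{(\beta+1)/\rho}$. The loser is bounded exactly when $\rho<\beta+1$.

2. **A case outside both [3] and [14].** Let $\mathbb P(D>x)\asymp x^{-2}e^{(\log x)^a}$ with $0<a<1$, and let $F(t)=e^{-t^{-b}}$ with $b>0$. Then $\log M_k\sim z_k^a$ and $\alpha(M)\asymp(\log M)^{1+1/b}$. The process explodes, and the loser is bounded, exactly when $a(1+1/b)>1$.

3. **Degree cutoffs.** Take exponential weights and degrees at most $a_n\to\infty$. Suppose $\mathbb P(B_n>x)\asymp x^{2-\tau}$ uniformly for $1\le x\le a_n/2$, where $\tau\in(2,3)$. Then $M_{n,k}\asymp\min(1/u_{n,k+1},a_n)^{3-\tau}$. The terms with $u_{n,k+1}\ge1/a_n$ are uniformly summable. The remaining terms contribute an amount of order $a_n^{\tau-3}\log n$, up to $o(1)$. So the loser is bounded exactly when $a_n/(\log n)^{1/(3-\tau)}\to\infty$.

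## 2. Proof of Theorem 1

### 2.1 Preliminaries

The function $g$ is increasing and concave, and
$$g(u)/u=\sum_{j\ge0}\mathbb P(B>j)(1-u)^j.$$
Hence $u_k\downarrow0$ and $M_k\uparrow\mathbb EB$, and $\theta_k:=\theta(M_k)$ is nonincreasing. Extend $g$ by $g(y)=g(1)$ for $y>1$. Then
$$g(y)\le\max(u_j,M_jy)\quad(y\ge0),\qquad g(y)\ge M_jy\quad(0\le y\le u_{j+1}). \tag{2}$$

Call $k$ *large* if $k\ge5$ and $M_k\ge1/u_0$. In particular $M_k\ge2$. For large $k$,
$$1-\frac{M_k}{M_{k+1}}\ge\frac{u_{k+1}}5,\qquad u_{k+1}\ge M_k^{-k-2},\qquad u_{2k+5}\le\frac{u_k^2}{16}. \tag{3}$$
For the first bound, the series above gives $g(u')/u'-g(u)/u\ge(u-u')(g(u)/u-1)$ when $u'<u$. Taking $u=u_{k+1}$ and $u'=u_{k+2}\le u/2$ yields $M_{k+1}\ge M_k(1+u_{k+1}/4)$, which implies the bound. The second follows from $u_{k+1}=u_0/(M_0\cdots M_k)$. For the third, monotonicity of $(M_j)$ gives $u_{2k}\le u_k^2/u_0$, and five more steps divide this by at least $16/u_0$.

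Let $Z(t)$ be the total number of children of the vertices with $T(x)\le t$. For $0<p<1$ put
$$v(t)=v_p(t)=1-\mathbb E(1-p)^{Z(t)}.$$
This function is nondecreasing and vanishes for $t<0$. As $p\downarrow0$ it decreases to $\mathbb P(V\le t)$.

As in the classical approach [8, 13], conditioning on the first generation gives $v(t)=g\big(p+(1-p)\mathbb Ev(t-X)\big)$ for $t\ge0$. Therefore
$$g\big(\max\{p,\mathbb Ev(t-X)\}\big)\le v(t)\le g\big(p+\mathbb Ev(t-X)\big),\qquad t\ge0. \tag{4}$$
We bound from both sides the time that $v$ takes to cross a block of levels $u_j$.

### 2.2 Crossing a block

**Lemma 4.** *If $k$ is large and $v(t)\ge u_{2k+1}$, then $v(t+(5k+6)\theta_k)\ge u_{k+1}$.*

*Proof.* Write $M=M_k$, $\alpha=\alpha(M)$ and $\theta=\theta_k$, so that $e^{\alpha\theta}=M$. Since
$$M^{-1}=\mathbb Ee^{-\alpha X}\le F(2\theta)+M^{-2},$$
we have $F(2\theta)\ge M^{-2}$. By (4), $v(s+2\theta)\ge g(M^{-2}v(s))$. Concavity gives $g(cu)\ge cg(u)$ for $0\le c\le1$, so by induction
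$$v(t+2i\theta)\ge M^{-2i}u_{2k+1-i},\qquad 0\le i\le k.$$
Put $\phi(s)=v(t+2k\theta+s)$. Then $\phi(0)\ge M^{-2k}u_{k+1}$, and it remains to recover the factor $M^{2k}$.

Let $s_0=(k+6)\theta$ and $s_1=s_0+2k\theta$. By (3), $M^{-1}-M_{k+1}^{-1}\ge M^{-k-3}/5>M^{-k-6}$. Hence
$$\rho:=M_{k+1}\,\mathbb E[e^{-\alpha X};X\le s_0]\ge M_{k+1}(M^{-1}-M^{-k-6})>1.$$

Suppose that $\phi(s_1)<u_{k+1}$. For $0\le s\le s_1$, (4) forces $\mathbb E\phi(s-X)<u_{k+2}$. Then (2) and (4) give $\phi(s)\ge M_{k+1}\mathbb E\phi(s-X)$.

Let $c=\inf_{0\le s\le s_1}e^{-\alpha s}\phi(s)>0$. The last inequality gives $e^{-\alpha s}\phi(s)\ge\rho c$ on $[s_0,s_1]$. So $c$ equals the infimum over $[0,s_0]$, and $c\ge e^{-\alpha s_0}\phi(0)$. It follows that
$$\phi(s_1)\ge e^{\alpha(s_1-s_0)}\phi(0)\ge u_{k+1},$$
a contradiction. ∎

**Lemma 5.** *If $k$ is large, $p\le u_{7k}$, and $v\le u_{7k}$ on $(-\infty,t)$, then $v\le u_k$ on $(-\infty,t+k\theta_{3k}/6)$.*

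*Proof.* Write $M=M_{3k}$, $\alpha=\alpha(M)$, $\theta=\theta_{3k}$ and $\phi(s)=v(t+s)$.

*Case 1: $M_{2k-1}\ge M^{1/4}$.* Let $c=\sup_{s\ge0}e^{-\alpha s}\phi(s)\le1$. For $s\ge0$ we have $\mathbb E\phi(s-X)\le u_{7k}+ce^{\alpha s}/M$. By (2) and (4),
$$c\le\max\Big(u_{3k-1},\ 2M_{3k-1}u_{7k}+c\,\frac{M_{3k-1}}{M_{3k}}\Big).$$
If $c$ is at most the second term, then (3) and $7k\ge6k+5$ give
$$c\le10M_{3k-1}u_{7k}/u_{3k}\le M_{3k-1}u_{3k}=u_{3k-1}.$$
So $c\le u_{3k-1}$ either way. Consequently
$$\phi(k\theta/4)\le u_{3k-1}M^{k/4}\le u_{3k-1}M_{2k-1}^k\le u_{2k-1}\le u_k.$$

*Case 2: $M_{2k-1}<M^{1/4}$.* For $k\le j\le2k-1$, Markov's inequality gives
$$F(\theta/2)\le e^{\alpha\theta/2}/M=M^{-1/2}\le1/(2M_j).$$
Suppose that $\phi\le u_{j+3}$ on $(-\infty,s)$. Let $y$ be the supremum of $\phi$ on $(-\infty,s+\theta/2)$. Split the expectation in (4) according to whether $X>\theta/2$. Using (2),
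$$y\le\max\big(u_j,\ 2M_ju_{j+3}+y/2\big)\le\max\big(u_j,\ (u_j+y)/2\big).$$
Hence $y\le u_j$. Starting from $s=0$, apply this with $j=k+3i$ for $i=\lceil k/3\rceil-1,\dots,0$. The total time gained is at least $k\theta/6$. ∎

Write $\Theta(K,L)=\sum_{K\le k<L}\theta_k$.

**Proposition 6.** *Let $K$ be large and $L\ge0$.*

1. *If $p\ge u_L$, then $v_p(12\,\Theta(K,L))\ge u_{2K+1}$.*
2. *If $p\le u_{3L}$, then $v_p(t)\le u_K$ for all $t<\Theta(3K,L)/108$.*

*Proof.* For part 1, (4) gives $v(0)\ge u_L$. This suffices if $L\le2K$. Otherwise apply Lemma 4, in decreasing order, to those $k\in\{2K,4K,8K,\dots\}$ that are less than $L$. The largest of them has $2k\ge L$, so the iteration can start at time $0$. The step with index $k$ costs
$$(5k+6)\theta_k\le6k\theta_k\le12\,\Theta(k/2,k).$$

For part 2 we may assume $3K<L$. Start from $v=0$ on $(-\infty,0)$. Apply Lemma 5, in decreasing order, to those $k\in\{K,7K,49K,\dots\}$ with $3k<L$. Each has $7k\le3L$, so $p\le u_{7k}$. The step with index $k$ gains
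$$k\theta_{3k}/6\ge\Theta(3k,21k)/108,$$
and the largest index has $21k\ge L$. ∎

*Proof of Theorem 1.* Suppose first that $\mathbb EB<\infty$. Then $\theta_k\ge\theta(\mathbb EB)>0$, so $S=\infty$. For large $s$,
$$\mathbb E\sum_{|x|=r}e^{-sT(x)}=(\mathbb EB\cdot\mathbb Ee^{-sX})^r\to0, \tag{5}$$
so there is no explosion.

If $\mathbb EB=\infty$, then all but finitely many $K$ are large. Let $L\to\infty$ in Proposition 6, with $p=u_L$ in part 1 and $p=u_{3L}$ in part 2. If $S<\infty$, we get
$$\mathbb P\big(V\le12\,\Theta(K,\infty)\big)\ge u_{2K+1}>0,$$
and $\Theta(K,\infty)\to0$ as $K\to\infty$. If $S=\infty$, we get $\mathbb P(V\le t)\le u_K$ for every $t$ and every large $K$. Hence $V=\infty$ almost surely. ∎

## 3. The branching process with offspring $B_n$

From now on assume (A). Sections 3 and 4 concern a single type, whose index we omit. A subscript $n$ means that $B_n$ replaces $B$.

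Let $\kappa_n=\min\{k:u_{n,k}<1/n\}$, so that $S_n=\Theta_n(0,\kappa_n)$. Since $g_n\to g$ uniformly, we have $u_{n,k}\to u_k$ and $\theta_{n,k}\to\theta_k$ for each fixed $k$. Thus $\kappa_n\to\infty$ and $\liminf S_n\ge S$. When $S<\infty$, put
$$\Delta=\limsup S_n-S\in[0,\infty].$$

Every vertex has a child, so the event $\{Z(t)\ge m\}$ is decided after inspecting at most $m$ offspring numbers. Therefore
$$\big|\mathbb P(Z_n(t)\ge m)-\mathbb P(Z(t)\ge m)\big|\le m\,d_{\rm TV}(B_n,B). \tag{6}$$

**Lemma 7.** *Fix $\gamma\in(0,1)$, and put $A=\lceil4/\gamma\rceil$.*

1. *If $S<\infty$ and $t>12\Delta$, then $\liminf\mathbb P(Z_n(t)\ge n^\gamma)>0$.*
2. *If $S<\infty$ and $108At<\liminf S_n-S$, then $\mathbb P(Z_n(t)\ge n^\gamma)\to0$.*
3. *If $S_n\to\infty$, then $\mathbb P(Z_n(t)\ge n^\gamma)\to0$ for every $t$.*

*Proof.* If $S<\infty$ then $M_k\to\infty$. Any fixed $K\ge5$ with $M_K>2$ is large for $B_n$ once $n$ is big enough. We use only such $K$.

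1. Choose $K$ with $12(\Delta+\Theta(K,\infty))<t$. Then $12\Theta_n(K,\kappa_n)<t$ eventually. Proposition 6 with $p=1/n$ gives
$$u_{n,2K+1}\le1-\mathbb E(1-1/n)^{Z_n(t)}\le\mathbb P(Z_n(t)\ge n^\gamma)+n^{\gamma-1}.$$
The left side tends to $u_{2K+1}>0$.

2. Let $L=\lceil\kappa_n/A\rceil$. The sequence $k\mapsto-\log u_{n,k}$ is convex, so for large $n$
$$-\log u_{n,3L}\le\log2+\frac{3L}{\kappa_n-1}\log n\le\gamma\log n.$$
Since $\theta_{n,k}$ is nonincreasing in $k$, we have $A\,\Theta_n(3K,L)\ge\Theta_n(3AK,\kappa_n)$. The lower limit of the right side is at least $\liminf S_n-S$. Proposition 6 with $p=n^{-\gamma}$ therefore gives, for large $n$,
$$(1-e^{-1})\,\mathbb P(Z_n(t)\ge n^\gamma)\le u_{n,K}.$$
Let $n\to\infty$ and then $K\to\infty$.

3. If $S<\infty$, use part 2. If $S=\infty$, then $Z(t)<\infty$ almost surely by Theorem 1. Apply (6), and let $n\to\infty$ and then $m\to\infty$. ∎

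## 4. From the tree to the graph

### 4.1 Exploration

We use the local convergence of the configuration model under (A) [12, Section 4.2], in the following form.

> **Local coupling.** The weighted graphs can be coupled with $(\mathcal T_1,\mathcal T_2)$ so that, for each fixed $r$, whp the balls of graph radius $r$ around $o_1$ and $o_2$ are disjoint and coincide with generations $0,\dots,r$ of the two trees, including the weights.

Longer explorations use two operations on unpaired half-edges. The first is the usual coupling by sampling with replacement; see [4, 12].

- **Pairing.** Draw one of all $\ell_n$ half-edges uniformly. If it is available, it becomes the mate. If not, nothing is revealed. The degrees minus one of the vertices drawn are i.i.d. copies of $B_n$.

- **Labelling.** Reveal the weight of the half-edge's edge, but not its mate. There is one exception: if the hidden mate was labelled earlier, the label is a new independent copy of $X$.

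Given the whole matching, each new label is a previously unused variable with the law of $X$. Hence, given the history, new labels are i.i.d. and the unpaired half-edges are uniformly matched. The true weight of an edge is the label of whichever half was labelled first.

The *time-ordered exploration* from a vertex finds that vertex at time $0$. When a vertex is found at time $s$, its unpaired half-edges are labelled one at a time and become *pending*. One with label $\xi$ is paired at time $s+\xi$, and the vertex drawn is then found. As long as every draw lands at a new vertex, this is the exploration of a weighted Galton–Watson tree with offspring law $B_n$ below the starting vertex.

Call the type *$t$-slow* if $\mathbb P(Z_n(t)\ge n^{0.1})\to0$.

**Lemma 8.** *If the type is $t$-slow, then for each fixed $r$, whp every vertex within graph distance $r$ of $o_2$ has weighted distance greater than $t$ from $o_1$.*

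*Proof.* Reveal the ball $\Omega$ of graph radius $r$ around $o_2$. Whp it omits $o_1$ and has total degree at most $n^{0.2}$.

Run the time-ordered exploration from $o_1$ until time $t$. The degree of $o_1$ is tight. So, by $t$-slowness, the vertices found in the coupled tree whp have total degree at most $n^{0.2}$. While this bound holds, the probability that some draw lands in $\Omega$ or at a vertex already found is $O(n^{0.4}/n)$. The probability that two half-edges still pending at time $t$ are mates is also $O(n^{0.4}/n)$.

Outside these events, all labels are true weights. The vertices found then form the weighted ball of radius $t$ around $o_1$, and they avoid $\Omega$. ∎

### 4.2 Connecting two vertices of large constant degree

**Lemma 9.** *Suppose $S<\infty$ and $\Delta<\infty$. For all $\varepsilon,\eta>0$ there is an $m$ such that the following holds for every fixed $C$.*

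*Let $\Omega$ be a vertex set of total degree at most $C$, and condition on some edges inside $\Omega$ and their weights. Let $x\ne y$ in $\Omega$ each have at least $m$ unpaired half-edges. Then, with conditional probability at least $1-\eta-o(1)$, there is a path from $x$ to $y$ of weight at most $288\Delta+\varepsilon$ whose interior avoids $\Omega$. The error term is uniform in these choices.*

*Proof.* Put $\delta=\varepsilon/49$ and $t=12\Delta+\delta$. Call a labelled half-edge *short* if its label is at most $\delta$. Theorem 1 implies $F(\delta)>0$.

**Trials.** A *trial* is a time-ordered exploration, run until time $t$ or until $\lceil n^{0.1}\rceil$ labels have been assigned, whichever comes first. It stops with *success* as soon as at least $n^{0.08}$ of its pending half-edges are short.

We claim that a trial on the $B_n$-tree succeeds with probability at least $2c$ for large $n$, where $c>0$ does not depend on $m$ or $C$. Choose $s>0$ with $q=\mathbb P(s<X\le\delta)>0$. Whp at least $qn^{0.1}/2$ of the first $\lceil n^{0.1}\rceil$ labels of the unstopped exploration lie in $(s,\delta]$. By Lemma 7(1), with probability bounded away from zero these labels are all assigned by time $t$.

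Cover $[0,t]$ by $\lceil t/s\rceil$ intervals of length $s$. In one of them, at least $n^{0.08}$ labels in $(s,\delta]$ are assigned. When the last of these is assigned, all of them are still pending. This proves the claim.

**Growth.** A *seed* is a short unpaired half-edge. To *try* a seed, pair it and run a trial from the vertex found. We grow first from $x$ and then from $y$, each time in twelve rounds.

- In round 1, take $m$ half-edges of the starting vertex in turn. Label each, and try it if it is short. Stop at the first success, and keep $\lceil n^{1/20}\rceil$ of the seeds it produced.

- In round $j=2,\dots,12$, try in turn the seeds kept from round $j-1$, skipping any that have become paired. Keep $\lceil n^{j/20}\rceil$ of the seeds produced by successful trials.

Three further rules apply.

(i) A draw is *bad* if it lands on a labelled or paired half-edge, in $\Omega$, or at a vertex already found in the current growth. A bad draw ends the trial in failure.

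(ii) If the total degree of the vertices found in the current growth exceeds $n^{0.8}$, that growth stops at once. We label $\lceil n^{0.7}\rceil$ of their unlabelled, unpaired half-edges, and keep $\lceil n^{0.6}\rceil$ short ones as seeds.

(iii) If a draw in the growth from $y$ is not bad and lands at a vertex found from $x$, the whole procedure stops.

**The growth is likely to be completed.** There are $O(n^{0.55})$ trials, and so $O(n^{0.65})$ draws and labels within trials. Thus whp no draw lands in $\Omega$, and rule (ii) can whp be carried out when it is invoked.

At any draw, at most $2n^{0.8}$ outcomes are bad. Given the past, a trial therefore contains a bad draw with probability $O(n^{0.1+0.8-1})=o(1)$. By the coupling with the tree, each trial succeeds, or triggers (ii) or (iii), with conditional probability at least $c$.

It follows that round 1 fails with probability at most $(1-cF(\delta))^m+o(1)$. Choose $m$ so that $(1-cF(\delta))^m\le\eta/2$.

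Now consider round $j\ge2$. A trial destroys at most one earlier seed other than its own, because it stops at its first bad draw. So, unless (ii) or (iii) intervenes, at least half of the seeds are tried. By comparison with a binomial variable, whp at least $cn^{(j-1)/20}/4$ of these trials succeed. Each success produces at least $n^{0.08}$ seeds, and at most $\lceil n^{(j-1)/20}\rceil$ seeds are destroyed in the round. Since $0.08>1/20$, enough seeds remain.

**The path.** In a draw that is not bad, the mate is unlabelled, so the edge has the weight shown by its label. Every vertex found in round $j$ is therefore within distance $j(t+\delta)$ of its starting vertex, along a path through found vertices. If (iii) occurs, we obtain a path from $x$ to $y$ of weight at most $24(t+\delta)$.

Otherwise each growth ends with $\lceil n^{0.6}\rceil$ seeds, and the second growth destroys only $O(n^{0.55})$ seeds of the first. Reveal the mates of the seeds of $x$ one by one. The probability that none is a seed of $y$ is at most $\exp(-c'n^{1.2}/\ell_n)=o(1)$, for a constant $c'>0$. An edge joining two seeds has weight at most $\delta$, since both its labels are short. The resulting path has weight at most
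$$24(t+\delta)+\delta=288\Delta+\varepsilon.$$
In both cases the interior of the path avoids $\Omega$. ∎

## 5. Proof of Theorem 2

We work in the local coupling. "Whp on $E$" means that the probability that $E$ occurs and the assertion fails tends to zero.

Suppose type $i$ is explosive, and let $V_i$ be its explosion time on the $B$-tree. Then $\mathbb P(V_i<\infty)$ is a positive fixed point of $g$. Since $g(u)>u$ on $(0,1)$, it equals one. So $W_i<\infty$ almost surely, and Theorem 1 gives $\mathbb P(W_i\le\varepsilon)>0$ for every $\varepsilon>0$. If type $i$ is not explosive, then $W_i=\infty$ almost surely.

The variable $W_i$ is the minimum of $X_i(o_iz)+V_i(z)$ over the children $z$ of $o_i$. So it is positive and has no finite atom. In particular, $W_1\ne W_2$ almost surely when at least one type is explosive.

We repeatedly use the following fact, which follows by induction along the path.

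> **(P)** Suppose a path from $o_i$ has type $i$ weight $s$, and the other type infects none of its vertices by time $s$. Then type $i$ infects its endpoint by time $s$.

### 5.1 The limiting set is finite

The idea that the loser faces a non-explosive and eventually subcritical environment comes from [6, 11]. On the tree it becomes a first-moment computation.

**Lemma 10.** *If type 1 is explosive, then almost surely $\mathcal L(a)$ is finite for every $0<a<W_2$.*

*Proof.* For $b>0$ let $q_b=\mathbb P(X_1+V_1>b)$, with independent summands. Then $q_b<1$, so
$$\mu_b:=\mathbb E\big[Bq_b^{B-1}\big]<\infty.$$
As $b\to\infty$ we have $q_b\to0$, and hence $\mu_b\to\mathbb P(B=1)<1$.

Call a downward path $x_0,x_1,\dots$ in $\mathcal T_2$ *$b$-sheltered* if, at each step $x_jx_{j+1}$, every other child $z$ of $x_j$ satisfies $X_1(x_jz)+V_1(z)>b$. These conditions involve only edges off the path. For a fixed non-root starting vertex, summing over the $b$-sheltered paths $\pi$ with $k$ edges gives
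$$\mathbb E\sum_\pi\exp\Big(-s\sum_{e\in\pi}X_2(e)\Big)=\big(\mu_b\,\mathbb Ee^{-sX_2}\big)^k.$$
This tends to zero for any $b$ if $s$ is large, and for $s=0$ if $b$ is large. So, almost surely, for all non-root starting vertices:

- for every rational $b>0$, every $b$-sheltered ray has infinite type 2 weight;
- for large $b$, there is no $b$-sheltered ray.

Suppose that $\mathcal L(a)$ is infinite for some $a<W_2$. It contains a ray $(y_k)$, and $T_2(y_k)$ increases to a limit $t_\infty\ge W_2>a$. Since $V_1(y_k)>T_2(y_k)-a$, a tail of the ray is $b$-sheltered for every $0<b<t_\infty-a$. The first statement above forces $t_\infty=\infty$. This contradicts the second. ∎

### 5.2 The loser's territory

**Lemma 11.** *Suppose type 1 is explosive. Whp on $\{W_1<W_2\}$, type 2 captures every vertex of $\mathcal L=\mathcal L(W_1)$.*

*Proof.* Let $W_1^{[r]}$ be the type 1 distance from $o_1$ to generation $r$ of $\mathcal T_1$. Let $V_1^{[r]}(y)$ be the type 1 distance from $y$ to its descendants in generation $r$ of $\mathcal T_2$. These quantities increase to $W_1$ and $V_1(y)$.

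By Lemma 10, for large $r$ the following holds on $\{W_1<W_2\}$, outside an event of arbitrarily small probability: $\mathcal L$ lies in generations less than $r$, and
$$T_2(y)<W_1^{[r]}+V_1^{[r]}(y)\qquad\text{for all }y\in\mathcal L.$$
Assume this, and assume that the local coupling holds to radius $r$.

Suppose type 1 infects a vertex of $\mathcal L$, and let $y$ be the first such vertex. Then $y\neq o_2$, and the infection path to $y$ avoids the parent of $y$. So this path starts by descending to generation $r$ of $\mathcal T_1$, and ends by ascending to $y$ from generation $r$ of $\mathcal T_2$. It therefore arrives after time $T_2(y)$. By (P), type 2 has already infected $y$, a contradiction.

Thus type 1 infects no vertex of $\mathcal L$. By (P), type 2 infects them all. ∎

**Lemma 12.** *Suppose $S^1<\infty$ and $\Delta_1:=\limsup S_n^1-S^1<\infty$. Put $a=W_1+288\Delta_1$. Whp on $\{a<W_2\}$, type 2 captures no vertex outside $\mathcal L(a)$.*

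*Proof.* Let $\partial$ be the set of vertices of $\mathcal T_2\setminus\mathcal L(a)$ whose parent lies in $\mathcal L(a)$. Given the unweighted trees, $T_2(y)$ is atomless for $y\ne o_2$ and independent of $(W_1,V_1(y))$. So, almost surely, $T_2(y)>a+V_1(y)$ for every $y\in\partial$.

Fix $\eta>0$. By Lemma 10 we can choose $R,H$ and $\varepsilon>0$ so that the following hold on $\{a<W_2\}$, outside an event of probability $\eta$:

- the set $Q$ of vertices in generations $0,\dots,R$ of $\mathcal T_2$ has at most $H$ elements;
- $\mathcal L(a)\cup\partial\subseteq Q$;
- $T_2(y)>a+V_1(y)+\varepsilon$ for all $y\in\partial$.

Take $m$ from Lemma 9 for type 1, with parameters $\varepsilon$ and $\eta/H$. Call a vertex a *hub* if it has at least $m$ children. Increase $m$ so that $Q$ contains a hub with probability at most $\eta$.

For $y\in Q\cup\{o_1\}$, let $y^*$ be the hub in the subtree of $y$ that is closest to $y$ in type 1 distance. A tree with bounded offspring does not explode, by the computation in (5). So a ray from $y$ of weight $V_1(y)$ contains a hub, a closest hub exists, and its distance from $y$ is at most $V_1(y)$. Choose $r>R$ so that all these hubs lie in generations at most $r$, outside an event of probability $\eta$.

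Now reveal $G_n$ and its weights breadth first from $o_1$ and $o_2$ down to generation $r$, *without pairing the forward half-edges of any hub*. Let $\Omega$ be the set of revealed vertices. Its total degree is tight. On the events above and the local coupling event, $Q\subseteq\Omega$. Moreover, each $y^*$ is the closest revealed hub in the subtree of $y$, so it is determined by the revealed data. It has at least $m$ unpaired half-edges.

Apply Lemma 9 to the pairs $(o_1^*,y^*)$ for $y\in Q$. Outside an event of probability $\eta+o(1)$, each pair is joined by a path of type 1 weight at most $288\Delta_1+\varepsilon$ whose interior avoids $\Omega$.

For $y\in\partial$, add the tree paths from $o_1$ to $o_1^*$ and from $y^*$ to $y$. We obtain a path from $o_1$ to $y$ that avoids $\mathcal L(a)$ and has type 1 weight at most
$$W_1+288\Delta_1+\varepsilon+V_1(y)<T_2(y).$$

If type 2 ever leaves $\mathcal L(a)$, it first does so at some $y\in\partial$, at time $T_2(y)$. Before then it has infected no vertex of the path just constructed. By (P), type 1 infects $y$ earlier, a contradiction. Since $\eta$ was arbitrary, the lemma follows. ∎

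### 5.3 Completing the proof

**Part (b).** On $\{W_1<W_2\}$, type 1 is explosive and $\Delta_1=0$. By Lemmas 10–12, whp on this event the set captured by type 2 is exactly the finite set $\mathcal L$. The same holds with the types exchanged.

Under (A), the proportion of vertices in the largest component converges in probability to the survival probability of the limiting tree [5]. This probability is one, because all degrees are at least two. Hence $(N_1(n)+N_2(n))/n\to1$ in probability, and (1) follows.

If both types are explosive, then $W_1,W_2$ are independent, positive, and have $0$ in their supports. So each order has positive probability. A non-explosive type has $W_i=\infty$ and loses.

**Part (c).** Lemma 8, (P) and the local coupling give the following statement, and its counterpart with the types exchanged.

> **(Q)** If type 1 is $t$-slow, then for each fixed $r$, whp type 2 captures every $x$ in generations $0,\dots,r$ of $\mathcal T_2$ with $T_2(x)\le t$.

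If $S^1_n,S^2_n\to\infty$, then both types are $t$-slow for every $t$, by Lemma 7(3). Both trees are infinite. Letting $r,t\to\infty$ in (Q) shows that $N_1(n)$ and $N_2(n)$ tend to infinity in probability.

**Part (a).** The last row of the table follows from part (c).

For the second row, $W_2=\infty$ almost surely. If $\limsup S_n^1<\infty$, then Lemmas 10 and 12 show that $N_2(n)$ is tight. Otherwise part (c) applies along a subsequence.

For the first row, sufficiency is part (b). For necessity, suppose that $S_n^1\not\to S^1$. Pass to a subsequence along which $\liminf S^1_n>S^1$. By Lemma 7(2), type 1 is then $t$-slow for some $t>0$. The event
$$E=\{W_1<W_2<t\}$$
has positive probability. Fix $k$.

On $E$, infinitely many $x\in\mathcal T_2$ have $T_2(x)\le t$. By (Q), $N_2(n)\ge k$ whp on $E$.

Also on $E$, only finitely many $x\in\mathcal T_2$ have $T_2(x)\le W_1$, while infinitely many $x\in\mathcal T_1$ have $T_1(x)\le W_1$. By the local coupling, whp on $E$ type 2 is confined to the former finite set until time $W_1$. By (P), $N_1(n)\ge k$ whp on $E$.

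Thus $\liminf\mathbb P(N_{\rm los}(n)\ge k)\ge\mathbb P(E)>0$ for every $k$ along the subsequence. So $N_{\rm los}(n)$ is not tight. ∎

## 6. Proof of Theorem 3

By the strong law of large numbers, i.i.d. degrees with finite mean satisfy (A) almost surely. We apply Theorem 2 conditionally on the degrees. It is enough to verify its hypotheses almost surely along a further subsequence of any given subsequence.

**Part (a).** Let $p_j=\mathbb P(D=j)$, and let $\hat p_j$ be the proportion of vertices of degree $j$ before the parity correction. For every integer $J\ge1$,
$$\mathbb E\sum_jj|\hat p_j-p_j|\le J^2n^{-1/2}+2J^{-\varepsilon}\,\mathbb ED^{1+\varepsilon}.$$
The parity correction changes the left side by $O(1/n)$. Take $J=\lceil n^{1/5}\rceil$ and normalize the measures $(j\hat p_j)$ and $(jp_j)$. For $0<\gamma<\min(1/10,\varepsilon/5)$, we obtain $n^\gamma d_{\rm TV}(B_n,B)\to0$ in probability. Pass to a subsequence along which this holds almost surely, and condition on the degrees.

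For an explosive type and any $t>0$, (6) and Theorem 1 give
$$\liminf\mathbb P(Z_n(t)\ge n^\gamma)\ge\mathbb P(V\le t)>0.$$
By Lemma 7(2), no further subsequence can have $\liminf S_n>S$. Hence $S_n\to S$. For a non-explosive type, $S_n\to\infty=S$ automatically. Now apply Theorem 2(b) or 2(c).

**Part (b).** We cut long gaps into a power law and place an atom at the far end of each gap. The infinite tree finds these atoms quickly, but graphs of suitable sizes do not contain them.

Choose integers $a_j\ge2$ recursively, and put
$$b_j=\lceil e^{j\sqrt{a_j}}\rceil,\qquad r_j=e^{-\sqrt{a_j}/j^2}.$$
We require
$$a_{j+1}\ge4b_j^2,\qquad r_j\le2^{-j},\qquad r_j\varphi(b_j)/b_j\le2^{-j}.$$
This is possible because $r_j\le2b_j^{-1/j^3}$ and $\varphi(x)\le x^{1+o(1)}$. For $d\ge2$ set
$$q_d=d^{-3/2}\,\mathbf 1\Big\{d\notin\bigcup_j(a_j,b_j)\Big\}+\sum_jr_j\mathbf 1\{d=b_j\},$$
and let $\mathbb P(D=d)$ be proportional to $q_d/d$. Then $\mathbb ED<\infty$ and $\mathbb E\varphi(D)<\infty$. Also, $\mathbb P(B=d-1)$ is proportional to $q_d$.

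*The tree explodes.* Put $\mu(x)=\sum_dq_d\min(d,x)$, so that $g(1/x)\asymp\mu(x)/x$. For large $x$ outside the gaps $(a_j,b_j)$, one of the intervals $[x/2,x]$ and $[x,2x]$ avoids the gaps. Hence $\mu(x)\ge c\sqrt x$ for all $x\ge2$ outside the gaps, for some $c>0$.

In the $j$th gap, $\mu(x)\ge\max(c\sqrt{a_j},r_jx)$. Splitting at $x=r_j^{-2}$ gives
$$\int_{a_j}^{b_j}\frac{dx}{x\mu(x)}\le\int_1^{r_j^{-2}}\frac{dx}{cx\sqrt{a_j}}+\int_{r_j^{-2}}^\infty\frac{dx}{r_jx^2}=\frac2{cj^2}+r_j.$$
This is summable, so $\int_{0+}du/g(u)<\infty$. Since $g(u)/u\to\infty$, the classical criterion quoted in Section 1.2 shows that exponential weights of any rate are explosive.

*The loser is unbounded.* Take $n=n_j=\lfloor\sqrt{b_j}\rfloor$. The probability that some sampled degree exceeds $a_j$ is at most
$$n_j\,\mathbb P(D\ge b_j)\le n_j\,\mathbb ED/b_j\to0.$$
Moreover, $\mathbb E[D^2;D\le a_j]=O(\sqrt{a_j}+b_{j-1})=O(\sqrt{a_j})$. Let $\nu_n=\sum_id_i(d_i-1)/\ell_n$ be the mean of $B_n$. By Markov's inequality, $\nu_{n_j}/\sqrt{a_j}$ is tight.

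For exponential weights of rate $\lambda$ we have $\alpha(M)=\lambda(M-1)$. Since $M_{n,k}\le\nu_n$,
$$S_n\ge\frac1{\lambda\nu_n}\sum_{k<\kappa_n}\log M_{n,k}\ge\frac{\log(n/2)}{\lambda\nu_n}.$$
Now $\log n_j\sim j\sqrt{a_j}/2$, so $S_{n_j}\to\infty$ in probability for both types. Theorem 2(c) gives $N_{\rm los}(n_j)\to\infty$ in probability. ∎
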